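# Monotonicity-based inversion of the $p$-Laplace equation in all dimensions: Runge approximation and localized potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inverse conductivity problem for the weighted $p$-Laplace equation, with $1<p<\infty$, $p\ne2$, in every dimension $n\ge2$. We prove Runge's approximation theorem for $p$-harmonic functions without using unique continuation, and we obtain localized potentials from it. Together with monotonicity relations, they show that real-valued data on an arbitrary boundary patch determine a piecewise constant conductivity with unknown partition. They also give a reconstruction formula for the outer shape of an inclusion, where earlier methods gave its convex hull.

## 1. Introduction

This article proves a uniqueness result and a shape reconstruction formula for the Calderón problem for the $p$-Laplacian. Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz domain and let $\Gamma\subseteq\partial\Omega$ be nonempty and relatively open. Let $\sigma\in L^\infty_+(\Omega)$, that is, $\sigma$ is bounded and has positive essential infimum. For $1<p<\infty$, $p\neq 2$, consider

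$$
\operatorname{div}(\sigma|\nabla u|^{p-2}\nabla u)=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega,\tag{1.1}
$$

with real $f$ supported in $\Gamma$. The local Dirichlet-to-Neumann (DtN) operator is formally

$$
\Lambda(\sigma)f=\sigma|\nabla u|^{p-2}\partial_\nu u|_\Gamma .
$$

Salo and Zhong [SZ] introduced the problem of finding $\sigma$ from $\Lambda(\sigma)$ and recovered $\sigma$ on the boundary. Brander [B] recovered its gradient there. Guo, Kar and Salo [GKS] proved uniqueness for ordered pairs of conductivities in the plane, and near a constant in higher dimensions. Cârstea and Feizmohammadi [CF] proved uniqueness for smooth planar conductivities and, for $n\ge3$, for real-analytic ones with a smallness condition on a directional derivative. For inclusions, the enclosure method [BKS] and the monotonicity method [BHKS] recover the convex hull. See [PMT] for recent work on nonlinear monotonicity methods.

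For $p=2$, piecewise constant conductivities and the outer shapes of inclusions have long been known to be determined [KV, HU]. The proofs use Runge approximation or the closely related localized potentials of [G]. Both come from unique continuation by linear duality [L, M]. For $p\ne2$ there is no such duality. Moreover, to our knowledge, unique continuation for $p$-harmonic functions is open when $n\ge3$. This has been the obstacle to going beyond the convex hull.

We follow the strategy that Harrach and Lin [HL] developed for the fractional Schrödinger equation. A Runge theorem (in their case that of [GSU]) yields solutions whose energy is large on one set and small on another. These solutions allow one to reverse the monotonicity relation between coefficient and data. Monotonicity tests themselves go back to [TR].

Our first task is therefore a Runge theorem. We show in Corollary 3.8 that, if $K\subset\mathbb R^n$ is compact with connected complement, then

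$$
\text{every function that is $p$-harmonic near $K$ is a $C^1(K)$-limit of entire $p$-harmonic functions.}\tag{1.2}
$$

Theorem 3.7 is a version with piecewise constant coefficients and local boundary data. It leads to our uniqueness result, Corollary 4.3: for piecewise constant $\sigma_0,\sigma_1$, whose partitions are unknown and may differ,

$$
\Lambda(\sigma_0)=\Lambda(\sigma_1)\quad\text{if and only if}\quad\sigma_0=\sigma_1.\tag{1.3}
$$

Our last main result concerns shapes. Let $\sigma_0$ be a known piecewise constant background, for example $\sigma_0=1$. Suppose that $\sigma\in L^\infty_+(\Omega)$ satisfies $\sigma\ge\sigma_0$, or satisfies $\sigma\le\sigma_0$, or is piecewise constant. Theorem 5.1 gives the outer support of the difference:

$$
\operatorname{out\,supp}(\sigma-\sigma_0)=\bigcap\{C:\ \exists\, t>0:\ -t\,\mathcal T_C\le\Lambda(\sigma)-\Lambda(\sigma_0)\le t\,\mathcal T_C\}.\tag{1.4}
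$$

Here $C$ runs through the complements of connected open sets that enter $\Omega$ through $\Gamma$, and $\mathcal T_C$ is computed from background solutions alone.

The proof of (1.2) uses the nonlinearity. We add to the boundary data a rapidly oscillating $p$-harmonic function $W$, which is huge inside a ball centered outside the domain and negligible outside that ball. Perturbations of $W$ see the conductivity $|\nabla W|^{p-2}$, which varies exponentially along rays. To leading order they solve a transport equation. This carries prescribed voltages (if $p>2$) or currents (if $p<2$) to the surface of the ball without smoothing them. In effect, the boundary has moved into the domain.

The functions $W$ are separable solutions of the kind studied in [Kr, KiV]. They are spherical analogues of the solutions of Wolff [W] used in [SZ, BKS, BHKS]. Our corrector is of the type used in periodic homogenization [BLP]. Gaining control by linearizing at a large auxiliary solution is in the spirit of Coron's return method [C], and the iteration over balls imitates Runge's pole pushing.

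Section 2 collects the forward theory. Section 3 contains the monotonicity relations, the Runge theorem and the localized potentials. We prove (1.3) in Section 4 and (1.4) in Section 5. Section 6 discusses the limits of the method.

## 2. The Dirichlet-to-Neumann operator for the $p$-Laplace equation

All functions are real-valued. Put

$$
a=p-2\neq0,\qquad J(\xi)=|\xi|^a\xi,\qquad \mathcal E(\xi,\zeta)=(J(\xi+\zeta)-J(\xi))\cdot\zeta .
$$

We write $\lesssim$ and $\approx$ for one-sided and two-sided bounds up to constants. We often use the elementary estimates

$$
\mathcal E(\xi,\zeta)\approx(|\xi|+|\zeta|)^a|\zeta|^2,\qquad |J(\xi+\zeta)-J(\xi)|\approx(|\xi|+|\zeta|)^a|\zeta|.\tag{2.1}
$$

Let $O$ be any bounded open set and $\sigma\in L^\infty_+(O)$. A *solution* in $O$ is a function $u\in W^{1,p}(O)$ with $\int_O\sigma J(\nabla u)\cdot\nabla\xi=0$ for all $\xi\in W^{1,p}_0(O)$. For a *supersolution*, this integral is nonnegative whenever $\xi\ge0$. We say that $u$ has *data* $\varphi$ if $u-\varphi\in W_0^{1,p}(O)$. Elements of $W^{1,p}_0(O)$ are extended by zero.

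**Lemma 2.1.**

(a) Each $\varphi\in W^{1,p}(O)$ is the data of exactly one solution. This solution minimizes $\int_O\sigma|\nabla u|^p$ and depends boundedly and continuously on $\varphi$. Solutions are continuous, obey the strong maximum principle, and attain smooth data continuously on smooth boundaries.

(b) If $u$ is a solution, $v$ is a supersolution and $(u-v)_+\in W_0^{1,p}(O)$, then $u\le v$. Being a supersolution is a local property, and it is preserved by taking the minimum of two.

(c) If solutions $v_k$ converge weakly to $v$ in $W^{1,p}(O)$, then $v$ is a solution and $v_k\to v$ in $W^{1,p}_{\rm loc}(O)$.

(d) Let $v_k,v$ be solutions with $v_k\to v$ in $L^p(O)$. If $\zeta\ge0$ is Lipschitz and $\zeta^p(v_k-v)\in W_0^{1,p}(O)$, then $\zeta\nabla(v_k-v)\to0$ in $L^p(O)$.

(e) If $v\in W^{1,p}(\mathbb R^n)$ vanishes a.e. on a bounded Lipschitz domain $Q$, then $\zeta_kv\to v$ in $W^{1,p}$ for Lipschitz cutoffs $\zeta_k$ that vanish near $\overline Q$. In particular, if also $v\in W_0^{1,p}(O)$, then $v\in W_0^{1,p}(O\setminus\overline Q)$.

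*Proof.* For (a) and (b) see [HKM, Chapters 3, 5 and 6]. For (c), test with $\zeta(v_k-v)$, where $0\le\zeta\in C_c^\infty(O)$. This gives $\int\zeta\,\mathcal E(\nabla v,\nabla(v_k-v))\to0$, and (2.1) applies. In (d), testing with $\zeta^p(v_k-v)$ first bounds $\zeta\nabla v_k$ in $L^p$ and then gives convergence in the same way. Part (e) follows from Hardy's inequality. ∎

Let $\mathcal D$ consist of the $f\in C_c^\infty(\mathbb R^n)$ that vanish near $\partial\Omega\setminus\Gamma$. Let $u_\sigma^f$ be the solution in $\Omega$ with data $f$. We define

$$
\langle\Lambda(\sigma)f,g\rangle=\int_\Omega\sigma J(\nabla u^f_\sigma)\cdot\nabla g\,dx,\qquad f,g\in\mathcal D .
$$

Only the energies $\langle\Lambda(\sigma)f,f\rangle=\int_\Omega\sigma|\nabla u_\sigma^f|^p$ will be used. Inequalities between DtN operators mean inequalities between these numbers for all $f\in\mathcal D$.

Conductivities on $\Omega$ are extended by $1$ to $\mathbb R^n$. A *split cylinder* at $x$ is a set $\{|y'|<r,\ |y_n|<d\}$, in Cartesian coordinates centered at $x$, together with a Lipschitz graph $y_n=g(y')$ with $g(0)=0$ and $\sup|g|<d$. The graph divides it into two Lipschitz domains, its *halves*.

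**Definition 2.2.**

(a) A function $\sigma$ is *piecewise constant* in an open set $U$ if there is a relatively closed *exceptional set* $S\subset U$ with $\mathcal H^{n-1}(S)=0$ and the following property. At each point of $U\setminus S$ there is a split cylinder on each half of which $\sigma$ is a.e. constant. If no $U$ is named, then $U=\mathbb R^n$.

(b) A *channel* is a connected open set $U\subset\mathbb R^n$ with $U\cap\partial\Omega\subseteq\Gamma$ and $U\setminus\overline\Omega\ne\emptyset$.

The cylinders can be taken arbitrarily small. Removing an exceptional set does not disconnect a connected open set.

Part (a) covers every finite partition of $\Omega$ into Lipschitz subdomains. Indeed, a Lipschitz set has density $1/2$ at $\mathcal H^{n-1}$-almost every boundary point. Counting the exterior of $\Omega$ as a piece, the points that lie on three boundaries therefore form an exceptional set.

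## 3. Monotonicity relations and localized potentials for the $p$-Laplace equation

### 3.1. Monotonicity relations

The following inequalities are due to Brander, Kar and Salo [BKS].

**Lemma 3.1.** Let $\sigma_0,\sigma_1\in L^\infty_+(\Omega)$, $f\in\mathcal D$ and $u_i=u^f_{\sigma_i}$. Then

$$
(p-1)\int_\Omega\sigma_0\Big(1-\big(\tfrac{\sigma_0}{\sigma_1}\big)^{\frac1{p-1}}\Big)|\nabla u_0|^p\le\langle(\Lambda(\sigma_1)-\Lambda(\sigma_0))f,f\rangle\le\int_\Omega(\sigma_1-\sigma_0)|\nabla u_0|^p .\tag{3.1}
$$

*Proof.* The upper bound holds because $u_1$ minimizes the $\sigma_1$-energy. For $j_0=\sigma_0J(\nabla u_0)$, Young's inequality gives

$$
\sigma_1|\nabla u_1|^p\ge p\,j_0\cdot\nabla u_1-(p-1)\sigma_1^{-1/(p-1)}|j_0|^{p'},\qquad p'=\tfrac p{p-1}.
$$

Integrate and use $\int j_0\cdot\nabla u_1=\int\sigma_0|\nabla u_0|^p$. ∎

### 3.2. Oscillating solutions and barriers

Fix a line $\ell$ through the origin and a compact set $X\subset\mathbb R^n\setminus\ell$. All estimates in this subsection hold on $X$, uniformly in a large parameter $\beta$.

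Let $s=-\log|x|$, and let $\theta\in(0,\pi)$ be the angle between $x$ and a fixed direction of $\ell$. The fields $e_s=|x|\nabla s$ and $e_\theta=|x|\nabla\theta$ are orthonormal. With $\partial_s=|x|e_s\cdot\nabla$ and $\partial_\theta=|x|e_\theta\cdot\nabla$,

$$
|x|\operatorname{div}(F_1e_s+F_2e_\theta)=\partial_sF_1-(n-1)F_1+\partial_\theta F_2+(n-2)\cot\theta\,F_2.\tag{3.2}
$$

For an angle $\alpha$ put

$$
N=1+a\sin^2\alpha>0,\qquad k=\frac{a\sin\alpha\cos\alpha}{N},\qquad E=(n-p)\cos\alpha-(n-2)\cot\theta\sin\alpha .
$$

Let $\alpha(\theta)$ and $m(\theta)>0$ solve

$$
\alpha'=\frac{-(p-1)\beta+E\cos\alpha}{N},\qquad\frac{m'}m=-\beta k+\frac{E\sin\alpha}N,\qquad\alpha(\tfrac\pi2)=0,\quad m(\tfrac\pi2)=1.\tag{3.3}
$$

The right-hand sides are smooth and periodic in $\alpha$, so the solution exists on $(0,\pi)$. Define

$$
W=\beta^{-1}e^{\beta s}m\cos\alpha,\qquad \nu=\cos\alpha\,e_s+\sin\alpha\,e_\theta,\qquad P=I+a\,\nu\otimes\nu,\qquad A=|\nabla W|^aP .
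$$

Direct multiplication gives

$$
P(e_s-ke_\theta)=\frac{p-1}N\,e_s.\tag{3.4}
$$

Finally, with $\lambda=-a(\beta+1)+n-2$, set

$$
H=1\quad\text{if }p>2,\qquad H=\beta^{-1}\exp\Big(\lambda s-\lambda\int_{\pi/2}^\theta k\,d\theta\Big)\quad\text{if }p<2,
$$

and put $\gamma=H^2|\nabla W|^a$.

**Lemma 3.2.**

(a) $W$ is $p$-harmonic in $\mathbb R^n\setminus\ell$, with $\nabla W=e^{(\beta+1)s}m\nu$ and $A=DJ(\nabla W)$. Moreover, $|\nabla W|\approx e^{\beta s}$ and $\beta|W|+\beta^{-1}|D^2W|\lesssim e^{\beta s}$.

(b) $\operatorname{div}(A\nabla H)=0$, and $|D^iH|\lesssim\beta^iH$ for $i\le2$. If $p<2$, then

$$
H\approx\beta^{-1}e^{|a|\beta s},\qquad A\nabla H=c_\beta(\theta)|x|^{1-n}e_s\quad\text{with }c_\beta\approx1.
$$

(c) $|x|\nabla\log\gamma=|a|\beta(e_s-ke_\theta)+O(1)$.

*Proof.* The equations (3.3) are equivalent to

$$
\tfrac{m'}m\cos\alpha-\alpha'\sin\alpha=\beta\sin\alpha,\qquad(p-1)\tfrac{m'}m\sin\alpha+\alpha'\cos\alpha=-(p-1)\beta\cos\alpha+E.
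$$

The first gives the formula for $\nabla W$. By (3.2), the second says that $\operatorname{div}J(\nabla W)=0$. Next,

$$
\beta k=-\frac a{2(p-1)}(\sin^2\alpha)'+O(1).
$$

Hence $\beta\int_{\pi/2}^\theta k\,d\theta=O(1)$ and $m\approx1$. Together with $\alpha'=O(\beta)$, this gives all the size estimates.

For $p<2$ we have $\lambda=|a|\beta+O(1)$ and $|x|\nabla H=\lambda H(e_s-ke_\theta)$. Now (3.4) and the choice of $\lambda$ give the formula for $A\nabla H$. This field is divergence free by (3.2).

Part (c) follows from $|x|\nabla\log|\nabla W|=\beta(e_s-ke_\theta)+O(1)$ and the formula for $\nabla H$. ∎

For a smooth function $f$ we introduce the corrected function

$$
f^\sharp=f-\frac a{4(p-1)\beta}\big(\cos2\alpha\ \partial_sf+\sin2\alpha\ \partial_\theta f\big).
$$

On $Hf^\sharp$, the linearized equation reduces to transport along rays.

**Lemma 3.3.** With a constant independent of $f$ and $\beta$,

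$$
\frac{\operatorname{div}(A\nabla(Hf^\sharp))}{H|\nabla W|^a}=\frac{(p-1)|a|\beta}{N|x|^2}\,\partial_sf+O\big(|Df|+|D^2f|+\beta^{-1}|D^3f|\big).\tag{3.5}
$$

*Proof.* Since $\operatorname{div}(A\nabla H)=0$, the left-hand side equals

$$
\gamma^{-1}\operatorname{div}(\gamma P\nabla f^\sharp)=\nabla\log\gamma\cdot P\nabla f^\sharp+\operatorname{div}(P\nabla f^\sharp).\tag{3.6}
$$

By (3.3), $|x|\nabla f^\sharp=Z+\beta^{-1}Z_1$, where

$$
Z=|x|\nabla f-\frac a{2N}\big(\sin2\alpha\ \partial_sf-\cos2\alpha\ \partial_\theta f\big)e_\theta .
$$

The field $Z_1$ is linear in $Df$ and $D^2f$. Its coefficients are smooth functions of $(x,\alpha)$, periodic in $\alpha$ and independent of $\beta$.

By Lemma 3.2(c), (3.4) and $e_s\cdot Z=\partial_sf$, the first term on the right of (3.6) is the main term of (3.5), up to $O(|Df|+|D^2f|)$.

In the second term, the only contribution of order $\beta$ is $|x|^{-2}\alpha'\partial_\alpha(e_\theta\cdot PZ)$. It vanishes because

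$$
e_\theta\cdot PZ=\big(N+\tfrac a2\cos2\alpha\big)\partial_\theta f=\tfrac p2\,\partial_\theta f
$$

does not depend on $\alpha$. All other contributions are bounded by the stated error. ∎

For $T\ge1$ and a small $\kappa>0$ put

$$
s_T=\frac{T+\log\beta}\beta\quad\text{if }p>2,\qquad s_T=\frac T\beta\quad\text{if }p<2,\qquad b_T=e^{-\kappa\beta(s-s_T)}.
$$

For $f=b_T$ and $\kappa\beta\ge1$, the main term of (3.5) is at most $-c\kappa\beta^2b_T$, and the error is at most $C\kappa^2\beta^2b_T$. We can therefore fix $\kappa\le\min\{1,p-1\}$ and $c_0>0$, independent of $T$, such that for large $\beta$

$$
\tfrac12b_T\le b_T^\sharp\le2b_T,\qquad\operatorname{div}(A\nabla(Hb_T^\sharp))\le-c_0\beta^2H|\nabla W|^ab_T.\tag{3.7}
$$

**Lemma 3.4.** Let $L\ge1$. Let $f$ be smooth near $X$, and suppose that $f$ is constant or that $\partial_sf<0$ on $X$. Then there is $T$ such that, for all large $\beta$, the function $g=H(f+Lb_T)^\sharp$ satisfies

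$$
\operatorname{div}J(\nabla(W+g))\le0\le\operatorname{div}J(\nabla(W-g))\qquad\text{on }X\cap\{s\ge s_T\}.
$$

*Proof.* By (3.5), $\operatorname{div}(A\nabla(Hf^\sharp))\le0$ for large $\beta$. So $\operatorname{div}(A\nabla g)$ is bounded above by the last expression in (3.7).

For $s\ge s_T$ we have, with constants independent of $T$,

$$
|\nabla g|\lesssim\beta H,\qquad|D^2g|\lesssim\beta^2H,\qquad\frac{\beta H}{|\nabla W|}\lesssim e^{-\kappa T}b_T .
$$

In particular $|\nabla g|\le\frac12|\nabla W|$ if $T$ is large. By Taylor's formula, the remainder $R_\pm=J(\nabla W\pm\nabla g)-J(\nabla W)\mp A\nabla g$ satisfies

$$
|\operatorname{div}R_\pm|\lesssim|\nabla W|^{a-1}|\nabla g||D^2g|+|\nabla W|^{a-2}|\nabla g|^2|D^2W|\lesssim e^{-\kappa T}\beta^2H|\nabla W|^ab_T .
$$

For large $T$, the linear term dominates. ∎

### 3.3. Moving the boundary

The next proposition is the main step.

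**Proposition 3.5.** Let $O$ be bounded and open, and let $B\Subset B'$ be concentric open balls. Suppose that $\sigma\in L_+^\infty(O)$ is constant on $O\cap B'$, and that some line through the center misses $\overline O\cap\overline{B'}$. Let $\varphi\in C_c^\infty(\mathbb R^n)$, and let $u$ be the solution in $O_*=O\setminus\overline B$ with data $\varphi$.

Then $u$ is a limit in $W^{1,p}(O\setminus\overline{B'})$ of solutions in $O$ whose data differ from $\varphi$ by Lipschitz functions with compact support in $B'$.

We first set up the proof. After a translation and scaling, $B$ is the unit ball, $B'=B_{1+3\delta}$, and $\sigma=1$ on $O\cap B'$. Extend $\sigma$ by $1$ outside $O$. Let $\ell$ be the given line, and let $X$ be a compact neighborhood of $\overline O\cap\overline{B'}$ that misses $\ell$. Fix $\chi\in C_c^\infty(B'\cap\operatorname{int}X)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline O\cap\overline{B_{1+2\delta}}$.

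Functions $\psi$ on $\partial B$ are extended to be constant on rays. We choose data $\varphi_\beta$ as follows.

* If $p>2$, let $\psi=\varphi|_{\partial B}$. Let $\tilde\varphi=\varphi$ outside $B$ and $\tilde\varphi=\chi\psi+(1-\chi)\varphi$ in $B$. Put
$$\varphi_\beta=\chi W+\tilde\varphi.$$
* If $p<2$, let $\psi\in C_c^\infty(O\cap\partial B)$ be arbitrary. Choose $d>0$ so that $O$ contains all points with $x/|x|\in\operatorname{supp}\psi$ and $0\le s\le2d$. Let $\vartheta(s)\in[0,1]$ be smooth, equal to $0$ for $s\le d$ and to $1$ for $s\ge2d$. Then $\vartheta\psi=\psi$ on $\partial O\cap\overline B$. Put
$$\varphi_\beta=\chi W+\varphi+\chi\vartheta H\psi.$$

Let $u_\beta$ be the solution in $O$ with data $\varphi_\beta$, and write

$$
h=u_\beta-\chi W,\qquad j=\sigma\big(J(\nabla u_\beta)-J(\nabla(\chi W))\big).
$$

Constants may now depend on $\varphi$ and $\psi$, but not on $\beta$. By Lemma 3.2, $\chi W\to0$ in $W^{1,p}(O_*)$. We also have

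$$
\Big|\int_Oj\cdot\nabla\xi\Big|\lesssim e^{-c\beta}\|\xi\|_{W^{1,p}(O_*)}\qquad\text{for }\xi\in W_0^{1,p}(O).\tag{3.8}
$$

To see this, split $\xi$ with a cutoff that equals $1$ on $B_{1+\delta}$ and is supported in $B_{1+2\delta}$. The inner part contributes zero. On the support of the outer part, $\nabla(\chi W)$ is exponentially small.

**Lemma 3.6.**

(a) There is $C_0\ge\sup|\varphi|$ such that, for large $\beta$, we have $|h|\le C_0$ in $O_*$ and $|h|\le C_0(1+H)$ in $O\cap B$.

(b) Let $C_1=0$ if $p>2$ and $C_1=C_0$ if $p<2$. For every $\varepsilon>0$ there is $T$ such that, for large $\beta$,

$$
|h-H\psi|\le C_1+4\varepsilon H\qquad\text{in }O\cap\{s\ge s_T\}.
$$

*Proof.* We prove the upper bounds. The lower bounds follow in the same way from subsolutions.

(a) Choose a ball $B_R\supset\overline O\cup\overline{B'}$. Let $\Psi_0$ be the solution in $B_R\setminus\overline B$ with values $1$ on $\partial B$ and $0$ on $\partial B_R$. Fix $c$ with $\max_{|x|=1+\delta}\Psi_0<c<1$. For small $c'>0$, the radial $p$-harmonic function

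$$
\Phi(x)=c+c'\int_{|x|}^1r^{-\frac{n-1}{p-1}}\,dr
$$

is above $\Psi_0$ on $|x|=1+\delta$ and below it on $|x|=1$. Let $\Psi$ equal $\Phi$ in $B$, $\min\{\Phi,\Psi_0\}$ for $1\le|x|\le1+\delta$, and $\Psi_0$ farther out. It is a nonnegative supersolution in $B_R\setminus\{0\}$.

If $p>2$, put $Y=W$ and $t=0$. If $p<2$, put $Y=W+H(L+Lb_T)^\sharp$ and $t=T$, where $L=1+\sup|\psi|$ and $T$ comes from Lemma 3.4. In both cases $Y$ is a supersolution in $O\cap\{\beta s>t\}$. In the layer $t+1\le\beta s\le t+3$ it satisfies $|Y|\lesssim1/\beta$.

Let $\Psi_*$ be the value of $\Psi$ at $\beta s=t+2$. Since $\partial_s\Psi\approx1$ in the layer, there is a constant $\mu>0$, independent of $\beta$, with

$$
\mu\Psi<\mu\Psi_*+Y\ \text{ at }\beta s=t+1,\qquad\mu\Psi>\mu\Psi_*+Y\ \text{ at }\beta s=t+3 .
$$

Let $v$ equal $\mu\Psi$ for $\beta s\le t+1$, equal $\mu\Psi_*+Y$ for $\beta s\ge t+3$, and equal the minimum of the two in the layer. Then $v$ is a supersolution in $O$. For large $\beta$ we have $v+\sup|\varphi|+1\ge\varphi_\beta$ in $O$. Comparison gives $u_\beta\le v+\sup|\varphi|+1$, which proves (a).

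(b) Fix $s_0>\max_X|s|$. Apply Lemma 3.4 with

$$
f=\psi+\varepsilon(2-s/s_0),\qquad L=2(2C_0+\sup|\psi|+1).
$$

Note that $\psi+\varepsilon<f<\psi+3\varepsilon$ and $f^\sharp=f+O(1/\beta)$.

For large $\beta$, the supersolution $W+C_1+H(f+Lb_T)^\sharp$ is strictly above $\varphi_\beta$ on $\partial O\cap\{s\ge s_T\}$. By (a) and (3.7), it is above $u_\beta$ near $\{s=s_T\}$. Comparison in $O\cap\{s>s_T\}$ gives

$$
h\le C_1+H\big(\psi+\tfrac72\varepsilon+2Lb_T\big).
$$

Now choose $T'>T$ with $2Le^{-\kappa(T'-T)}\le\varepsilon/2$. The assertion holds with $T'$. ∎

*Proof of Proposition 3.5 for $p>2$.* Fix $\varepsilon>0$ and put

$$
z=(h-\tilde\varphi-4\varepsilon)_+\in W_0^{1,p}(O),\qquad\omega=|\nabla(\chi W)|^a .
$$

By Lemma 3.6, $z$ is uniformly bounded and vanishes for $s\ge s_T$. Hence $\omega\lesssim\beta^a$ on $\{z>0\}$. Also $\omega\lesssim1$ outside $B$.

Since $\tilde\varphi$ is Lipschitz, (2.1) and Young's inequality give

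$$
j\cdot\nabla z\ge c(\omega|\nabla z|^2+|\nabla z|^p)-C(\omega+1)\qquad\text{on }\{z>0\}.
$$

Take $\xi=z^{p-1}$ in (3.8) and absorb the exponentially small term. This gives

$$
\int_Oz^a(\omega|\nabla z|^2+|\nabla z|^p)\lesssim1+\int_{O\cap B}\omega z^a .\tag{3.9}
$$

For $y(s)$ vanishing at large $s$, integration by parts gives

$$
\int_0^\infty e^{a\beta s}y^2\,ds\le\frac4{(a\beta)^2}\int_0^\infty e^{a\beta s}(y')^2\,ds .
$$

Applied to $z^{p/2}$ on rays, this yields $\beta^2\int_{O\cap B}\omega z^p\lesssim\int_O\omega z^a|\nabla z|^2$. For any $\eta>0$,

$$
z^a\le\eta\beta^2z^p+\eta^{-a/2}\beta^{-a}\mathbf 1_{\{z>0\}}.
$$

Insert this in (3.9) with $\eta$ small. The first term is absorbed, and the second contributes $O(1)$. Thus $\int_Oz^a|\nabla z|^p\lesssim1$.

It follows that $y_\beta=(z-\varepsilon)_+$ is bounded in $W_0^{1,p}(O)$. Since $s_T\to0$, every weak limit point of $y_\beta$ vanishes on $B$. By Lemma 2.1(e), it lies in $W_0^{1,p}(O_*)$.

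Let $v_\beta$ be the solution in $O_*$ with data $\varphi_\beta+5\varepsilon+y_\beta$. These data dominate $u_\beta$, so $u_\beta\le v_\beta$ in $O_*$. They are bounded in $W^{1,p}(O_*)$, and their weak limit points lie in $\varphi+5\varepsilon+W_0^{1,p}(O_*)$. By Lemma 2.1(a) and (c), $v_\beta\to u+5\varepsilon$ in $L^p_{\rm loc}(O_*)$.

The corresponding lower bound is proved in the same way. Since $\varepsilon$ is arbitrary and $u_\beta$ is uniformly bounded in $O_*$, we get $u_\beta\to u$ in $L^p(O_*)$. Finally, apply Lemma 2.1(d) with $\zeta=0$ near $\overline B\cup\operatorname{supp}\chi$ and $\zeta=1$ outside $B'$. ∎

*Proof of Proposition 3.5 for $p<2$.* Restrict $\beta$ to a sequence, independent of $\psi$, along which $c_\beta$ converges weakly-$*$ to some $c_\infty\approx1$. Since $p<2$, (2.1) gives, for $D=J(\xi+\zeta)-J(\xi)$ and $\mathcal E=\mathcal E(\xi,\zeta)$,

$$
|D|^2\lesssim|\xi|^a\mathcal E,\qquad|D|^{p'}\lesssim\mathcal E,\qquad|\zeta|^p\lesssim\mathcal E+|\xi|^p,\qquad|\zeta|\lesssim(|\xi|^{-a}\mathcal E)^{1/2}+\mathcal E^{1/p}.\tag{3.10}
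$$

*Step 1: energy bound across $\partial B$.* Put $s^*=\log\beta/(|a|\beta)$. Let $\eta(s)$ be a cutoff that equals $1$ for $s\le s^*$ and $0$ for $s\ge s^*+1/\beta$, with $|\nabla\eta|\lesssim\beta$. The layer between these levels has volume $O(1/\beta)$. In it, $|\nabla W|^a\approx1/\beta$ and $H\approx1$, so $|h|\lesssim1$.

For large $\beta$, $\xi=\eta^2(h-\varphi)=\eta^2(u_\beta-\varphi_\beta)$ is admissible in (3.8). With $\mathcal E=\mathcal E(\nabla(\chi W),\nabla h)$ we obtain

$$
\int_O\eta^2\mathcal E\lesssim\int_O\eta^2|j||\nabla\varphi|+\int_O\eta|\nabla\eta||j|+e^{-c\beta}\big(1+\|\nabla h\|_{L^p(O_*)}\big).
$$

We have $\int_O|\nabla\eta|^2|\nabla W|^a\lesssim1$. The first three inequalities in (3.10) and Young's inequality therefore give $\int_O\eta^2\mathcal E\lesssim1$. Thus $u_\beta$ is bounded in $W^{1,p}(O_*)$, and $j$ is bounded in $L^{p'}(O\cap\{s\le s^*\})$.

*Step 2: the current in $B$.* Let $x_0$ lie in a fixed compact subset of $O$, with $s(x_0)\ge s^*$. Let $Q_i$ be the ball of radius $i/\beta$ about $x_0$, so that $Q_2\subset O\cap B$ for large $\beta$. Put $\omega_0=e^{a\beta s(x_0)}\le1$. On $Q_2$, uniformly in $x_0$,

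$$
|\nabla W|^a\approx\omega_0,\qquad\beta H\approx\omega_0^{-1},\qquad H\gtrsim1,\qquad\beta H/|\nabla W|=o(1).
$$

For $|t|\le\sup|\psi|$ let $w=W+tH$. Then $|\nabla w|\approx|\nabla W|$, and

$$
J(\nabla w)=J(\nabla W)+tA\nabla H+F,\qquad\|F\|_{L^\infty(Q_2)}=o(1).
$$

Put $z=u_\beta-w=h-tH$ and $D=J(\nabla u_\beta)-J(\nabla w)$. The field $D+F=j-tA\nabla H$ is divergence free. Test it with $\zeta^2z$, where $\zeta$ is a standard cutoff between $Q_1$ and $Q_2$. By the first and last inequalities in (3.10),

$$
\frac1{|Q_1|}\int_{Q_1}D\cdot\nabla z\lesssim\omega_0\beta^2\|z\|_\infty^2+\omega_0^{-1}\|F\|_\infty^2+\|F\|^{p'}_\infty ,
$$

with norms taken on $Q_2$. Since $|D|^2\lesssim\omega_0\,D\cdot\nabla z$, it follows that

$$
\frac1{|Q_1|}\int_{Q_1}|j-tA\nabla H|^2\lesssim\sup_{Q_2}|h/H-t|^2+o(1).\tag{3.11}
$$

First take $t=0$, use Lemma 3.6(a), and sum over a covering with bounded overlap. Together with Step 1 and $p'>2$, this shows that $j$ is bounded in $L^2_{\rm loc}(O)$.

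Next take $t=\psi(x_0)$. By Lemma 3.6(b), $h/H\to\psi$ locally uniformly in $O\cap B$. Hence $j-\psi A\nabla H\to0$ in $L^2_{\rm loc}(O\cap B)$.

These two facts and Lemma 3.2(b) give, for every $\xi\in C_c^\infty(O)$,

$$
\int_{O\cap B}j\cdot\nabla\xi\to\int_Bc_\infty\psi|x|^{1-n}e_s\cdot\nabla\xi\,dx=-\int_{\partial B}c_\infty\psi\xi\,dS.\tag{3.12}
$$

*Step 3: the limit problem.* Let $V$ be the closure in $W^{1,p}(\mathbb R^n\setminus\overline B)$ of the restrictions of functions in $C_c^\infty(O)$. Poincaré's inequality holds on $V$, by integration along rays. So for each $g\in V^*$ there is a unique $v_g\in\varphi+V$ with

$$
\int_{O_*}\sigma J(\nabla v_g)\cdot\nabla\xi=g(\xi)\qquad\text{for all }\xi\in V .
$$

By (2.1), $v_g$ depends continuously on $g$.

Put $g_\psi(\xi)=\int_{\partial B}c_\infty\psi\xi\,dS$. We have $h-\varphi\in V$. By Step 1, Lemma 2.1(c), (3.8) and (3.12), every weak limit point of $u_\beta$ in $W^{1,p}(O_*)$ equals $v_{g_\psi}$. The uniform bound in $O_*$ gives convergence in $L^p(O_*)$. As for $p>2$, Lemma 2.1(d) then gives $u_\beta\to v_{g_\psi}$ in $W^{1,p}(O\setminus\overline{B'})$.

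*Step 4: choice of $\psi$.* The given solution is $u=v_g$ for a functional $g$ that vanishes on $W_0^{1,p}(O_*)$. Suppose that $\xi\in V$ is annihilated by all $g_\psi$. Then its trace vanishes on $O\cap\partial B$. The trace vanishes on the rest of $\partial B$ by the definition of $V$. The cutoffs of Lemma 2.1(e) now show that $\xi\in W_0^{1,p}(O_*)$, so $g(\xi)=0$.

Since $V$ is reflexive, the Hahn–Banach theorem shows that $g$ is a norm limit of functionals $g_\psi$. The corresponding $v_{g_\psi}$ converge to $u$, and a diagonal choice finishes the proof. ∎

### 3.4. Runge approximation

**Theorem 3.7.** Let $\sigma\in L^\infty_+(\Omega)$. Let $G\subset\mathbb R^n$ be open and connected with $G\setminus\overline\Omega\ne\emptyset$, and suppose that $\sigma$ is piecewise constant in $G$ with empty exceptional set. Let $K\subset G$ be compact, let $\varphi\in C_c^\infty(\mathbb R^n)$, and let $u$ be the solution in $\Omega\setminus K$ with data $\varphi$.

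Then there are solutions $u_k$ in $\Omega$, with data in $\varphi+C_c^\infty(G)$, such that

$$
\int_{\Omega\setminus G}\big(|u_k-u|^p+|\nabla(u_k-u)|^p\big)\,dx\to0 .
$$

*Proof.* Consider open sets $O\subseteq\Omega$ with $\Omega\setminus O\Subset G$. Let $\mathcal R(O)$ be the closure in $L^p(\Omega\setminus G)$ of the pairs $(v,\nabla v)$, where $v$ is a solution in $O$ with data in $\varphi+C_c^\infty(G)$. By Lemma 2.1(a), data in $\varphi+W^{1,p}_0(G)$ give the same closure. We must show that $\mathcal R(\Omega\setminus K)\subseteq\mathcal R(\Omega)$.

For two such sets,

$$
O'\subseteq O\quad\text{implies}\quad\mathcal R(O)\subseteq\mathcal R(O').\tag{3.13}
$$

Indeed, a solution $v$ in $O$ with data $\varphi'$ is a solution in $O'$ with data $\varphi'+\zeta(v-\varphi')$. Here $\zeta\in C_c^\infty(G)$ equals $1$ near the closure of $\Omega\setminus O'$.

Call a compact set $M\subset G$ *removable from $O$* if $\mathcal R(O\setminus M)\subseteq\mathcal R(O)$. Removals can be composed. By (3.13), compact subsets of removable sets are removable.

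*Step 1.* Let $Q\subseteq G$ be open and connected. Suppose that $\sigma$ is constant on $O\cap Q$ and that $O$ misses a ball in $Q$. We claim that every compact $M\subset Q$ is removable from $O$.

Suppose that $O$ misses $B(x,r)$ and that $B(x,2r)\subset Q$. For a unit vector $e$ put $y=x+re/2$, $B=B(y,0.7r)$ and $B'=B(y,0.8r)$. A line through $y$ perpendicular to $e$ meets $\overline{B'}$ inside $B(x,r)$, because $0.5^2+0.8^2<1$. By Proposition 3.5, $\overline B$ is removable from $O$, and from every smaller set of our class.

Finitely many such balls $B$ cover $\overline{B(x,1.1r)}$, so this closed ball is removable. We can then repeat the argument at any center within distance $r/10$ of $x$. For small $r$, a finite chain of these steps covers $M$.

*Step 2.* Let $Q\Subset G$ be a split cylinder with $\sigma$ constant on its halves $Q^\pm$. Suppose that $O$ misses a ball in $Q$. We claim again that every compact $M\subset Q$ is removable.

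We may assume that the ball lies in $Q^+$. Let $M_k$ be an increasing compact exhaustion of $Q^+$. Each $M_k$ is removable by Step 1. By Lemma 2.1(e), the spaces $W_0^{1,p}(O\setminus M_k)$ decrease to $W_0^{1,p}(O\setminus\overline{Q^+})$. For fixed data, the corresponding minimizers of $\int_O\sigma|\nabla v|^p$ therefore converge weakly, and their energies converge. By uniform convexity they converge strongly. Hence $\overline{Q^+}$ is removable.

After this removal, $\sigma$ is constant on the part of $Q$ that remains. Step 1 and (3.13) give the claim.

*Step 3.* Since $G$ is connected, $K$ is covered by finitely many cylinders $Q_1,\dots,Q_l$ as in Step 2, where $Q_1$ contains a ball outside $\overline\Omega$ and each later cylinder meets an earlier one. Choose compact sets $M_i\subset Q_i$ that cover $K$, such that $M_i$ contains a ball in each nonempty $Q_i\cap Q_{i'}$. Starting from $O=\Omega$, Step 2 removes them one after another. ∎

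**Corollary 3.8.** Let $K\subset\mathbb R^n$ be compact with connected complement, and let $u$ be $p$-harmonic near $K$. For every $\varepsilon>0$ there is a $p$-harmonic function $v$ on $\mathbb R^n$ with $|u-v|+|\nabla u-\nabla v|<\varepsilon$ on $K$.

*Proof.* Choose a bounded open set $O\supset K$ such that $u$ is $p$-harmonic near $\overline O$. Since $\mathbb R^n\setminus K$ is connected, $\mathbb R^n\setminus O$ lies in a connected open set $G$ whose closure misses $K$. By Lemma 2.1(a), $u$ is a limit in $W^{1,p}(O)$ of solutions with smooth data.

Apply Theorem 3.7 to these, with $\sigma=1$, any ball $\Omega\supset\overline O$, and the compact set $\overline\Omega\setminus O$. We obtain $p$-harmonic functions in $\Omega$ that converge to $u$ in $W^{1,p}$ near $K$. By the interior $C^{1,\alpha}$ estimates [D], they converge in $C^1$ on $K$.

Now fix $B_R\supset K$. Choose $v_1$, $p$-harmonic in $B_{R+2}$, within $\varepsilon/2$ of $u$ in $C^1$ on $K$. Inductively choose $v_{i+1}$, $p$-harmonic in $B_{R+i+2}$, within $2^{-i-2}\varepsilon$ of $v_i$ in $C^1(\overline{B_{R+i}})$. The limit of the $v_i$ is the required function. ∎

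### 3.5. Localized potentials

**Corollary 3.9.** Let $\sigma\in L^\infty_+(\Omega)$ be piecewise constant in a channel $U$, and let $M\subset U\cap\Omega$ have positive measure. Then there are $f_k\in\mathcal D$ with

$$
\int_M|\nabla u_\sigma^{f_k}|^p\,dx\to\infty\qquad\text{and}\qquad\int_{\Omega\setminus U}|\nabla u_\sigma^{f_k}|^p\,dx\to0 .
$$

*Proof.* Let $S$ be the exceptional set. Choose concentric balls $D_1\Subset D_2\Subset D_3\Subset(U\cap\Omega)\setminus S$ with $|D_1\cap M|>0$. Put

$$
G=U\setminus(S\cup\overline{D_1}),\qquad K=\overline{D_3}\setminus D_2 .
$$

The set $G$ is connected. Take $\varphi\in C_c^\infty(D_3)$ with $\varphi=x_1$ on $D_2$. The solution in $\Omega\setminus K$ with data $\varphi$ equals $x_1$ in $D_2$ and $0$ outside $\overline{D_3}$.

Theorem 3.7 gives solutions $u_k$ in $\Omega$, with data in $C_c^\infty(U)\subset\mathcal D$, such that

$$
\int_{M\cap D_1}|\nabla u_k|^p\to|M\cap D_1|,\qquad\varepsilon_k:=\int_{\Omega\setminus U}|\nabla u_k|^p\to0 .
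$$

The equation is homogeneous, so we may multiply $u_k$ by $(\varepsilon_k+1/k)^{-1/(2p)}$. ∎

## 4. Converse monotonicity relations and the $p$-Calderón problem

By Lemma 3.1, $\sigma_1\le\sigma_0$ implies $\Lambda(\sigma_1)\le\Lambda(\sigma_0)$. We now show that the opposite ordering on a channel can be seen in the data, whatever the coefficients are elsewhere.

**Theorem 4.1.** Let $\sigma_0,\sigma_1\in L^\infty_+(\Omega)$, and let $U$ be a channel in which at least one of them is piecewise constant. Suppose that $\sigma_1\ge\sigma_0$ a.e. in $U$, with strict inequality on a set of positive measure. Then $\Lambda(\sigma_1)\not\le\Lambda(\sigma_0)$.

*Proof.* Choose $M\subset U\cap\Omega$ of positive measure on which $\sigma_1-\sigma_0$ has a positive lower bound. For both $i=0$ and $i=1$,

$$
\langle(\Lambda(\sigma_1)-\Lambda(\sigma_0))f,f\rangle\ge c\int_M|\nabla u_{\sigma_i}^f|^p-C\int_{\Omega\setminus U}|\nabla u^f_{\sigma_i}|^p.\tag{4.1}
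$$

For $i=0$ this follows from the lower bound in (3.1). For $i=1$ it follows from the upper bound with the coefficients interchanged. Corollary 3.9, applied to the piecewise constant coefficient, makes the right-hand side tend to $+\infty$. ∎

**Lemma 4.2.** Let $\sigma_0,\sigma_1\in L^\infty_+(\Omega)$ be piecewise constant in a channel $U$, and not a.e. equal there. Then there is a channel $U'\subseteq U$ in which $\sigma_1-\sigma_0$ does not change sign and does not vanish a.e.

*Proof.* Remove both exceptional sets from $U$. Consider the open set of points of $U$ near which $\sigma_0=\sigma_1$ a.e. Let $U_0$ be a component of it that contains a ball outside $\overline\Omega$. Then $Y=U\cap\partial U_0$ is nonempty, and $\sigma_1-\sigma_0$ does not vanish a.e. near any point of $Y$.

It suffices to find a split cylinder $Q\subset U$ at a point of $Y$ such that $\sigma_1-\sigma_0$ is constant on each half. One of these constants is then zero and the other is not, so $U'=U_0\cup Q$ works.

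Take $x\in Y$, and let $\Sigma_i$ be the graph for $\sigma_i$ at $x$. Choose a cylinder $Q_0\subset U$ for $\Sigma_0$ inside a cylinder for $\Sigma_1$. Then choose a cylinder $Q_1\subset Q_0$ for $\Sigma_1$.

If some point of $Y\cap Q_0$ lies off one of the graphs, then one coefficient is constant near it. A small cylinder for the other coefficient at that point works.

Otherwise $Y\cap Q_0\subset\Sigma_0\cap\Sigma_1$. Each half of $Q_i$ then lies in $U_0$ or is disjoint from it. Since $x\in Y$, exactly one half lies in $U_0$. Hence $Y\cap Q_i=\Sigma_i\cap Q_i$ for $i=0,1$. The two graphs therefore coincide in $Q_1$, and $Q=Q_1$ works. ∎

**Corollary 4.3.** Let $n\ge2$, $1<p<\infty$, $p\ne2$, and let $\Gamma\subseteq\partial\Omega$ be nonempty and relatively open. If $\sigma_0,\sigma_1\in L^\infty_+(\Omega)$ are piecewise constant and $\Lambda(\sigma_0)=\Lambda(\sigma_1)$, then $\sigma_0=\sigma_1$ a.e.

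*Proof.* The union of $\Omega$ and a small ball centered on $\Gamma$ is a channel. If the coefficients differ, Lemma 4.2 and Theorem 4.1 show that the DtN operators differ. ∎

## 5. Shape reconstruction by linearized tests

Let $\sigma_0\in L_+^\infty(\Omega)$ be a known piecewise constant conductivity. In analogy with [HU], the *outer support* of $\sigma-\sigma_0$ is

$$
\operatorname{out\,supp}(\sigma-\sigma_0)=\Omega\setminus\bigcup\{U:\ U\text{ is a channel and }\sigma=\sigma_0\text{ a.e. in }U\}.
$$

If the support is compact in $\Omega$, this is the support together with the regions that it cuts off from $\Gamma$. If its complement in $\Omega$ is also connected, it is the support itself.

For measurable $C\subseteq\Omega$ define the test functional

$$
\mathcal T_C(f)=\int_C|\nabla u^f_{\sigma_0}|^p\,dx,\qquad f\in\mathcal D .
$$

By (3.1), it is the derivative of $\langle\Lambda(\sigma_0+t\mathbf 1_C)f,f\rangle$ at $t=0$.

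**Theorem 5.1.** Let $\sigma\in L_+^\infty(\Omega)$. Suppose that $\sigma\ge\sigma_0$, or that $\sigma\le\sigma_0$, or that $\sigma$ is piecewise constant. Then, for every channel $U$ and $C=\Omega\setminus U$,

$$
\sigma=\sigma_0\text{ a.e. in }U\quad\text{if and only if}\quad\exists\,t>0:\ -t\,\mathcal T_C\le\Lambda(\sigma)-\Lambda(\sigma_0)\le t\,\mathcal T_C .
$$

Consequently, (1.4) holds.

*Proof.* If $\sigma=\sigma_0$ in $U$, both weights in (3.1) are bounded and vanish outside $C$. This gives the two inequalities.

Otherwise there is a channel $U'\subseteq U$ in which $\sigma-\sigma_0$ has one sign and does not vanish a.e. In the first two cases take $U'=U$, and in the third use Lemma 4.2. Choose $M\subset U'\cap\Omega$ of positive measure on which $|\sigma-\sigma_0|$ has a positive lower bound. Let $f_k$ be given by Corollary 3.9 for $\sigma_0$, $U'$ and $M$. By (4.1),

$$
|\langle(\Lambda(\sigma)-\Lambda(\sigma_0))f_k,f_k\rangle|\to\infty,\qquad\text{while}\qquad\mathcal T_C(f_k)\le\mathcal T_{\Omega\setminus U'}(f_k)\to0 .
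$$

So the test fails for every $t$. ∎

## 6. Discussion and Outlook

Runge approximation and localized potentials hold for the $p$-Laplacian in every dimension, and the proof needs no information about the critical points of solutions. The transport term in (3.5) carries the factor $|p-2|$. The argument thus covers exactly the exponents that the classical duality proof does not. In the two ordered cases of Theorem 5.1, the unknown conductivity is only bounded and measurable, and the inclusion needs neither a regular boundary nor a jump.

We have not solved the $p$-Calderón problem for general variable conductivities. The coefficient in Theorem 3.7 is arbitrary outside $G$, but must be piecewise constant inside. The reason is that Proposition 3.5 needs an exact solution $W$, since a small relative error in an exponentially large solution would overwhelm the transported data. Constructing such solutions for smooth coefficients is a natural next step.

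The results are also qualitative. Each removal of a ball uses data of exponentially large amplitude, and the next removal must transport these data in turn. We make no claim about stability. Evaluating the tests in (1.4), however, requires only background solutions and none of the special functions used in the proof.
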